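\documentclass[twoside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}{\operatorname{def}}

\begin{document}

\title{Disjointness of the Pascal-Adic Transformation from Systems of Small Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be the Pascal-adic transformation, with any of its nonatomic ergodic
measures. We study the weighted ergodic sums
$$\sum_i \psi(i)\,h(T^ix)$$
along its Rokhlin towers, for arbitrary bounded weights $\psi$. We show that
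very few shifts of $\psi$ can correlate with a given tower, and that distant
towers are uncorrelated at every shift. It follows that an ergodic system
which is not disjoint from $T$ needs $(\log N)^{1/2-o(1)}$ words of length $N$
to cover its orbits, and $N^{1-o(1)}$ Hamming balls to cover its names. Both
exponents are sharp, and they are attained by every nontrivial factor of $T$.
In particular, $T$ is disjoint from every ergodic system of finite rank or of
local rank one.
\end{abstract}

\section{Introduction}

\subsection{The Pascal-adic transformation and its basic blocks}

Vershik proposed the Pascal-adic transformation $T$ as a first test case for
the ergodic theory of adic transformations on classical graphs (see
\cite{V11}). It acts on $X=[0,1[$, and its nonatomic ergodic measures are the
Bernoulli measures $\mu_p$, $0<p<1$. The construction is recalled in the
appendix.

We index the Rokhlin tower $\tau_{n,k}$ by the \emph{vertex} $v=(a,b)=(k,n-k)$.
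Its \emph{level} is $|v|=a+b$, its \emph{slope} is $a/|v|$, and its height is
$$L(v):=\binom{a+b}{a}.$$
A real function $h$ on $X$ is \emph{dyadic} if it depends on finitely many
binary digits. For $|v|$ large, the values of $h$ along the tower form a word
$h_v$ of length $L(v)$, the \emph{basic block} at $v$, and
\begin{equation}\label{concat}
h_{(a,b)}=h_{(a-1,b)}\,h_{(a,b-1)}.
\end{equation}
We write $h_v^\circ$ for this word minus its mean value. Words are indexed
from $0$ and extended by zero to $\Z$.

Janvresse, de la Rue and Velenik \cite{JRV} found that the partial sums of
$h^\circ_v$ draw self-affine curves; see \cite{LM} for further results. These
are ergodic sums with constant weights. Which systems $T$ can be joined with
depends on sums with arbitrary weights, and those are the subject of this
paper.

\subsection{Two ways of counting names}

Let $(Y,\nu,S)$ be an ergodic automorphism and $B\subset Y$ a measurable set.
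The \emph{$N$-name} of $y$ is $(\mathbf 1_B(S^iy))_{0\le i<N}$. Two words of
length $N$ are \emph{$\eps$-close} if they differ in at most $\eps N$ places.
\begin{itemize}
\item $K_B(\eps,N)$ is the least number of words such that, outside a set of
measure $\eps$, the $N$-name of $y$ is $\eps$-close to one of them. This is the
measure complexity of \cite{F97b,KT}.
\item $R_B(\eps,N)$ is the least number of words such that, outside a set of
measure $\eps$, the $N$-name of $S^{-u}y$ is $\eps$-close to one of them for
some $u\in[N/4,3N/4]$. It plays the role of the number of towers of height $N$
needed to describe $B$.
\end{itemize}
The system has \emph{local rank one} if, for some fixed $\kappa>0$, every
finite partition can be approximated arbitrarily well, on a Rokhlin tower of
measure at least $\kappa$, by unions of rungs. This class contains all ergodic
systems of finite rank, such as rotations, primitive substitutions and interval
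exchanges \cite{F97a}. Two systems are \emph{disjoint} if their only joining is
the product measure \cite{Fu}.

\subsection{Earlier work}

The transformation $T$ is totally ergodic and topologically weakly mixing
\cite{MP}, and it is loosely Bernoulli \cite{JR}. Vershik conjectured that it
is weakly mixing; see \cite{AP} for the arithmetic side of this problem, and
\cite{Bo} for a recent criterion for eigenvalues. His plan in \cite{V11} was to
show that $K_B$ is unbounded for every nontrivial $B$, and an estimate in this
direction, for the supremum metric, is in \cite{LMM}. M\'ela and Petersen
\cite{MP} conjectured that $T$ is not of local rank one, and asked about its
factors and joinings. The same questions about weak mixing and rank are raised
in the last section of \cite{JRV}.

Weak mixing says that $T$ is disjoint from the systems with bounded $K_B$. Our
main result, Theorem~\ref{main}, finds the exact exponents up to which
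disjointness persists, for every $p$. Both conjectures are special cases.

\section{Results}

A vertex $v=(a,b)$ is \emph{$\delta$-central} if $\min(a,b)\ge\delta|v|$. In
the next two theorems, $h$ is a fixed dyadic function with $|h|\le1$, and
$\delta,\eps>0$ and $0<\gamma\le 3/10$ are fixed.

\begin{theorem}\label{few}
Let $V$ be a $\delta$-central vertex of large enough level $n$. Let
$\psi:\Z\to[-1,1]$ be supported on an interval of length at most $L(V)/\eps$.
Then there are at most $\exp(n^\gamma)$ integers $u$ such that
$$\Bigl|\sum_i h^\circ_V(i+u)\,\psi(i)\Bigr|\ \ge\ \eps L(V).$$
\end{theorem}

When $\psi$ is another basic block, far enough from $V$, there is no such $u$
at all.

\begin{theorem}\label{far}
Let $V=(a,b)$ and $U=(a',b')$ be $\delta$-central, with $n=|V|$ large enough
and $\eps\le L(U)/L(V)\le1/\eps$. Assume one of the following.
\begin{itemize}
\item[(i)] $\max(a,b)-\max(a',b')\ge n^{0.3}$, and $U$ is within distance
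$n^{2/3}$ of $V$.
\item[(ii)] $a-a'\ge n^\gamma$, $U$ is within distance $n^{0.31}$ of $V$, and
at least $\eps n^\gamma$ integers in $]a-n^\gamma,a]$ have a prime factor
$\ell\ge n^{0.4}$ with $\operatorname{dist}(b,\ell\Z)\ge n^{1/3}$.
\end{itemize}
Then $\bigl|\sum_i h^\circ_V(i+u)h^\circ_U(i)\bigr|\le\eps L(V)$ for all
$u\in\Z$.
\end{theorem}

\subsection{Ergodic interpretation}

\begin{theorem}\label{main}
Let $0<p<1$, and let $(Y,\nu,S)$ be an ergodic automorphism which is not
disjoint from $(X,\mu_p,T)$. Then there are $B\subset Y$ and $\eps>0$ such
that, for every $\gamma>0$ and all large $N$,
\begin{equation}\label{lower}
R_B(\eps,N)\ge(\log N)^{1/2-\gamma},\qquad
K_B(\eps,N)\ge N\exp\bigl(-(\log N)^\gamma\bigr).
\end{equation}
Moreover, $(Y,\nu,S)$ is not of local rank one.
\end{theorem}

The exponents cannot be improved, as $T$ itself shows.

\begin{theorem}\label{sharp}
Let $0<p<1$ and let $B\subset X$ satisfy $0<\mu_p(B)<1$. For every small enough
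$\eps>0$,
$$R_B(\eps,N)=(\log N)^{1/2+o(1)},\qquad K_B(\eps,N)=N^{1+o(1)}.$$
\end{theorem}

Thus passing to a nontrivial factor never lowers either exponent.

\begin{corollary}
For every $p$, the system $(X,\mu_p,T)$ is disjoint from every ergodic system
of local rank one. In particular it is disjoint from all rank-one
transformations, primitive substitutions and ergodic interval exchanges. It is
weakly mixing, and all its nontrivial factors have infinite rank.
\end{corollary}

\subsection{Outline of the argument}

If many shifts correlate with $\psi$, a filtered version of $h_V$ has a very
accurate approximate period. The block structure spreads this period to all the
lengths $L(v)$ in a wide strip of the Pascal triangle. So the relevant
frequencies $\theta$ make all these $\theta L(v)$ nearly integers. An
arithmetic lemma then forces $\theta$ to be very close to a special rational
number, and these rationals are shown to carry little energy. This gives
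Theorem~\ref{few}.

For Theorem~\ref{far}, reduction modulo many primes shows that two distant
blocks, laid on top of each other, display their sub-blocks at too many
different shifts.

\section{Proofs}

\subsection{Conventions}

We write $e(x)=\exp(2\pi ix)$, and $\|x\|$ for the distance from $x$ to $\Z$.
The constants $c,C>0$ depend only on the fixed parameters. ``Central'' means
$\delta'$-central for some fixed $\delta'>0$. A \emph{row} is a set of vertices
of the same level.

Iterating \eqref{concat} decomposes the block $v$ into blocks of lower level,
its \emph{descendants}. The \emph{depth} of a descendant is the difference of
levels. A uniformly chosen position in $v$ lies in a nested sequence of
descendants, the \emph{descent} from $v$. It is a Markov chain, which moves
from $(a,b)$ to $(a-1,b)$ with probability $a/(a+b)$, and otherwise to
$(a,b-1)$. To \emph{cut} a block at $\Lambda$ is to decompose it into its
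maximal sub-blocks of length at most $\Lambda$. The \emph{axis} of $v$ is the
segment $[0,v]$. The standard estimates on the descent listed in the appendix
will be used freely.

\subsection{Two arithmetic lemmas}

\begin{lemma}\label{gcd}
Let $v=(a,b)$ be central and $1\le r\le\frac12\min(a,b)$. Then
$$\gcd\{L(a+i,b-i):|i|\le r\}\ \le\ L(v)\,(Cr/|v|)^{r/2}.$$
\end{lemma}

\begin{proof}
MacMahon's determinant (see \cite{Kr}) is
$$\det\left(\binom{a+b}{a+i-j}\right)_{0\le i,j\le r}
=\prod_{i=0}^r\frac{i!\,(a+b+i)!}{(a+i)!\,(b+i)!}.$$
It is a nonzero multiple of the $(r+1)$th power of the gcd. The $i$th factor on
the right is at most $L(v)(Cr/|v|)^i$.
\end{proof}

\begin{lemma}\label{exact}
There are $\eps_0,C_0>0$ with the following property, for $t$ large. Let $I$ be
a segment in the plane, of length at least $\log^6t$ and gradient in
$[-C,-1/C]$, and let $\rho\ge C_0\log t$. Suppose that all vertices within
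$2\rho$ of $I$ are central, of level $\asymp t$, and satisfy
$\|\theta L(v)\|\le\eps_0$. Then there is $\theta'\in\R$ such that, for all $v$
within $\rho$ of $I$,
$$\theta'L(v)\in\Z\quad\text{and}\quad|\theta-\theta'|L(v)\le\eps_0.$$
\end{lemma}

\begin{proof}
Call \emph{solution} a function satisfying $u(a,b)=u(a-1,b)+u(a,b-1)$. As in
Pisot's method, write $\theta L=m+f$, with $m$ integer-valued and
$|f|\le\eps_0<1/3$. Both $m$ and $f$ are solutions near $I$. The operators
$$\Pi u(a,b):=u(a+1,b+1)-u(a,b),\qquad \cR u(a,b):=a\,u(a,b-1)-b\,u(a-1,b)$$
preserve solutions. The solutions killed by $\cR$ are the multiples of $L$. On
solutions we have $\Pi=\sigma^{-1}+1+\sigma$, where $\sigma$ is the shift along
rows. Put $k:=\lceil\log t\rceil$ and $\omega:=e(1/6)$.

\emph{Step 1.} Within $3\rho/2$ of $I$,
\begin{equation}\label{decay}
|\Pi^jf|\le C\eps_04^{-j}\qquad(0\le j\le k+2).
\end{equation}
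We use the device by which summable homoclinic points are built in \cite{LSV}.
On the torus, the symbol $1-z_1-z_2$ of Pascal's rule vanishes only at
$(\omega,\bar\omega)$ and $(\bar\omega,\omega)$. Its modulus is comparable to
the distance to these points. The symbol $(z_1z_2)^{-1}-1$ of $\Pi$ also
vanishes there. Apply Cauchy's estimates on polydiscs of radius proportional to
that distance. They show that the derivatives of order $j-1$ of
$((z_1z_2)^{-1}-1)^j/(1-z_1-z_2)$ are at most $C^jj!$. So the Fourier
coefficient of this quotient at $x\in\Z^2$ is at most $C(Cj/|x|)^{j-1}$.

Truncate $f$ to a square of radius $C_1j$. The truncation violates Pascal's
rule only at $O(C_1j)$ boundary points. Convolving the violations with these
Fourier coefficients gives $|\Pi^jf|\le C\eps_0C_1j(C/C_1)^{j-1}$ at the
centre. For $C_1$ large this proves \eqref{decay} when $j\ge2$, and the cases
$j\le1$ are trivial.

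\emph{Step 2.} The function $z:=\cR f=-\cR m$ is integer-valued. By Leibniz's
rule and \eqref{decay}, $|\Pi^{k+1}z|\le Ct4^{-k}<1$. Hence $\Pi^{k+1}z=0$ near
$I$. So each row of $z$ satisfies the recurrence
$(1+\sigma+\sigma^2)^{k+1}z=0$. One passes from a row to the next by
$1+\sigma$, which is invertible over $\Z$ modulo this recurrence. Therefore $z$
is determined by $2k+2$ consecutive values in a row. Within $\rho+1$ of $I$, it
agrees with an integer-valued solution on $\Z^2$ killed by $\Pi^{k+1}$. Such
solutions span a space of dimension $2k+2$.

The functions $u_s(a,b):=(1+s)^{a+b}s^{-b}$ are solutions, with
$\cR u_s=s\partial_su_s$ and $\Pi u_s=(s^{-1}+1+s)u_s$. For $s=\omega^{-2}$ we
get $u(a,b):=\omega^{b-a}$, and
$$\Pi^j\cR^ju=j!\,(-i\sqrt3)^ju,\qquad\Pi^{j+1}\cR^ju=0.$$
Consequently
$$z=2\operatorname{Re}\sum_{j=0}^kc_j\cR^ju.$$
If $2\operatorname{Re}(wu)$ is integer-valued, then $i\sqrt3\,w\in\Z[\omega]$.
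Apply this to $\Pi^kz,\Pi^{k-1}z,\dots$ in turn. With
$N:=(3^{k+1}k!)^{k+1}$, we obtain $Nc_j\in\Z[\omega]$ and
$|Nc_j|\le\exp(C\log^3t)$.

\emph{Step 3.} We show that $c_0=0$. Pascal's rule extends $m$, with integer
values, to the part of the bounding rectangle of $I$ lying above $I$. The
identity $z=-\cR m$ extends as well. This region contains a square of side
$6\log^5t$.

Let $\ell$ be a prime with $k<\ell\le\log^5t$. The square contains points with
$a\equiv b\equiv0\pmod\ell$ at which $u$ takes each of its six values. At these
points $\cR m$ and all the $\cR^ju$, $j\ge1$, are divisible by $\ell$. Hence
$\ell$ divides $Nc_0$ in $\Z[\omega]$. The product of these primes exceeds
$|Nc_0|$, so $c_0=0$.

\emph{Step 4.} Thus $z=\cR y$, where
$y:=2\operatorname{Re}\sum_{j\ge1}c_j\cR^{j-1}u$. It follows that $f=y+\eta L$
for some real $\eta$. Suppose $y\ne0$, and let $d\ge1$ be the largest index
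with $c_d\ne0$. Since $\Pi^dz$ is integer-valued,
$d!\,3^{d/2}|c_d|\ge1/\sqrt3$. So $|\Pi^{d-1}y|\ge1/(2d)$ at one of any three
consecutive points of a row.

On the other hand, $\Pi^df=\eta\Pi^dL$ and $0\le\Pi^{d-1}L\le\Pi^dL$. Hence
$$|\Pi^{d-1}y|\le|\Pi^{d-1}f|+|\Pi^df|\le C\eps_04^{-d}.$$
This is impossible if $\eps_0$ is small. So $f=\eta L$, and we take
$\theta':=\theta-\eta$.
\end{proof}

\subsection{Ergodic sums at rational frequencies}

Let $g$ be a dyadic function with $|g|\le2$, and put
$$A_v(\theta):=\frac1{L(v)}\sum_ig_v(i)e(-i\theta).$$
If $\theta L(v)\in\Z$, let $G_v(\theta)$ be the largest $G$ such that $\theta L$
is an integer at all descendants of $v$ of depth at most $G$. For
$\theta\notin\Z$ we have $G_{(a,b)}(\theta)<\min(a,b)$, because $L=1$ on the
border of the triangle.

\begin{proposition}\label{major}
Fix $0<\alpha<1/2$. If $U$ is central, of large level $t$, then
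$$\sum_{\substack{\theta\in\R/\Z,\ \theta\ne0\\ G_U(\theta)\ge t^\alpha}}
|A_U(\theta)|^2\ \le\ t^{-c}.$$
\end{proposition}

\begin{proof}
\emph{Step 1: killing the descent.} The block $(a,b)$ consists of $(a-2,b)$,
two adjacent copies of $(a-1,b-1)$, and $(a,b-2)$. (This repetition is the Kink
Lemma of \cite{MP}.) Suppose the descent goes from $v$ to $v'$ in two steps.
Put $\chi:=|\cos\pi\theta L(v')|$ if $v'=v-(1,1)$, and $\chi:=1$ otherwise.
Then
\begin{equation}\label{FK}
|A_v(\theta)|\le\E\bigl[\chi\,|A_{v'}(\theta)|\bigr].
\end{equation}
At each even depth, we kill the descent from $U$ with probability $1-\chi$. If
$\|\theta L\|$ is large at a vertex of odd depth, it is at least half as large
at one of the two children. So parity will only affect constants.

Fix $\theta\notin\Z$ with $G:=G_U(\theta)\ge t^\alpha$. In Steps 2 to 4 we show
that
\begin{equation}\label{survive}
\text{the descent survives to depth $G+t^{\alpha/4}$ with probability at most
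$t^{-c}$.}
\end{equation}
In these steps we only consider vertices within $t^{2/3}$ of the axis of $U$.
They are central and of level $\asymp t$. Note that $\theta L\notin\Z$ at
\emph{every} descendant of $U$ of depth $G+1$. Indeed, any two neighbours in
that row add up to an integer.

\emph{Step 2: sheltered vertices.} Let $\rho:=t^{\alpha/100}$. Call $v$
\emph{calm} if $\|\theta L\|\le\eps_0$ within distance $3\rho$ of $v$. By
Lemma~\ref{exact} there is then $\theta_v$ with $G_v(\theta_v)\ge\lfloor\rho\rfloor$
and $|\theta-\theta_v|L(v)\le2^{-\rho/3}$. The last bound holds because $L$ at
least doubles when we add $(1,1)$ to a vertex.

Let $\Gamma$ be a large constant, and let
$\rho^4\le k\le t^{\alpha/4}/(2\Gamma)$. Call $v$ \emph{$k$-sheltered} if it
has a calm descendant $v'$, of depth at most $k$, with
$G_{v'}(\theta_{v'})\ge\Gamma k$. We claim that, from a vertex which is not
$k$-sheltered, the descent is killed within $(\Gamma+2)k$ steps with
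probability at least some constant $c_1>0$.

From any vertex, consider the expected position $\bar v$ after $\rho^2$ steps.
If $\|\theta L\|>\eps_0$ somewhere within $4\rho$ of $\bar v$, the descent is
killed there with probability at least $c/\rho$. Otherwise it visits a calm
vertex with probability at least $c$. Repeating this trial, we see that with
probability $1-o(1)$ the descent is killed or visits a calm vertex within $k$
steps.

So suppose that it is at a calm vertex $v'$, with
$G':=G_{v'}(\theta_{v'})<\Gamma k$. Let $n'$ be the level at depth $G'$ below
$v'$. On the descendants of $v'$, put
$$u_j(a):=(-1)^a\,\theta_{v'}L(a,n'-j-a)\bmod1.$$
Then $u_0=0$ and $u_j(a)-u_j(a-1)=u_{j-1}(a)$. So $u_1$ is a constant
$\xi\ne0$. Since $L(a-1,b)=aL(a,b)/(a+b)$, we have $n'\xi=0$ modulo $1$.
Moreover, $u_J$ is a polynomial modulo $1$ with leading term
$\xi\binom a{J-1}$. Take $J:=\lceil300/\alpha\rceil+1$.

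We use Weyl's theorem in the form of \cite[Proposition 4.3]{GT}: if a
polynomial $\sum_{j\le d}\xi_j\binom xj$ is not $\eta$-equidistributed modulo
$1$ on an interval of $M$ integers, there is $1\le q\le C(d,\eta)$ with
$\|q\xi_d\|\le C(d,\eta)M^{-d}$. Apply it to $u_J$, with a small fixed $\eta$,
on the $M=\lfloor\sqrt{G'}\rfloor$ values of $a$ nearest to the axis of $v'$.
In the first case, $\|u_J\|\ge1/8$ at half of these values. In the second case,
$\|q\xi\|<1/t$; hence $q\xi=0$ modulo $1$, and $\|u_1\|\ge1/q$ on the whole
row. In both cases the descent is killed with probability at least $c$ within
$G'+J+1$ steps. This proves the claim.

\emph{Step 3: sheltered vertices are rare.} Let $v_1$ and $v_2=v_1+(x,-x)$ be
$k$-sheltered descendants of $U$ of depth $G+k$. We claim that
$x\notin[10k,\Gamma k/2]$.

Suppose otherwise, and let $v_1',v_2'$ be their calm descendants. These have a
common descendant $v''$ at depth at most $x+2k\le\Gamma k$ below each of them.
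Both $\theta_{v_i'}L(v'')$ are the integer nearest to $\theta L(v'')$. So
$\theta_{v_1'}=\theta_{v_2'}=:\theta'$.

Let $v^*$ be the coordinatewise maximum of $v_1'$ and $v_2'$. In the row of
$v''$, every descendant of $v^*$ is a descendant of $v_1'$ or of $v_2'$. So
$\theta'L\in\Z$ on them. By Pascal's rule, the same holds at all descendants of
$v^*$ in higher rows. Since $|v^*|\ge|v_1|+x-2k$, these include at least $x/2$
consecutive vertices of depth $G$ below $U$. On them, $(\theta-\theta')L$ is an
integer. By Lemma~\ref{gcd}, the gcd of their lengths is at most
$$e^{Cx}(Cx/t)^{x/10}L(v_1')<L(v_1').$$
As $|\theta-\theta'|L(v_1')\le1$, we get $\theta=\theta'$. But then
$\theta L\in\Z$ at a vertex of depth $G+1$, a contradiction.

\emph{Step 4: proof of \eqref{survive}.} Take $k_i\approx\Gamma^{2i}\rho^4$,
with $G+k_i$ even, for $0\le i<m$, where $m\asymp\log t/\log\Gamma$ is as large
as Step 2 allows. Call $i$ \emph{bad} if the descent is at a $k_i$-sheltered
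vertex at depth $G+k_i$.

With probability $1-O(1/t)$, the position at depth $G$ is within
$\sqrt G\log t$ of the axis. Each such position has probability at most
$C/\sqrt G$. Given this position, the law of the next $t^{\alpha/4}$ steps is
at most twice that of independent steps with the slope of $U$.

Fix these steps. By Step 3, the condition ``$i$ is bad'' confines the position
at depth $G$, inside any interval of length $\Gamma k_i/2$, to a subinterval of
length $10k_i$. Apply this from the largest scale to the smallest. We find that
$j$ prescribed indices are all bad for a proportion at most $(C/\Gamma)^j$ of
the positions. So the probability that half of the indices are bad is at most
$$C\,2^m(C/\Gamma)^{m/2}\log t+O(1/t),$$
which is at most $t^{-c}$ for $\Gamma$ large. The ranges of depth used in Step
2 for different $i$ are disjoint. So the probability of surviving with fewer
than $m/2$ bad indices is at most $(1-c_1)^{m/2}$. This gives \eqref{survive}.

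\emph{Step 5: summation.} Let $\eta>0$ be a small constant. Group the
frequencies into $O(\log t)$ classes $H\le G_U(\theta)\le(1+\eta)H$, with
$t^\alpha/2\le H\le t/2$ an integer. Fix a class. Let $v^*$ be the descendant
of depth $H$ nearest to the axis, and let $Q$ be the gcd of the lengths of all
descendants of depth $H$. The class lies in $\frac1Q\Z/\Z$. Lemma~\ref{gcd},
with $r=\lfloor cH\rfloor$, gives $Q\le e^{-cH}L(v^*)$ for a constant $c$
independent of $\eta$.

Stop the descent at the first vertex $v_\tau$ of even depth with
$L(v_\tau)\le t^2Q$. Then $L(v_\tau)\ge Q$. Up to depth $(1+2\eta)H$, the
descent stays within $\eta H$ of the axis, except with probability $e^{-cH/2}$
or $e^{-c'H}$ for some $c'=c'(\eta)>0$. On that event $L\ge e^{-C\eta H}L(v^*)>t^2Q$
at that depth, if $\eta$ is small, so the descent has not yet stopped. By
\eqref{FK}, \eqref{survive} and the Cauchy--Schwarz inequality,
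$$|A_U(\theta)|^2\le2t^{-c}\,\E|A_{v_\tau}(\theta)|^2$$
for every $\theta$ in the class. Finally, Parseval's identity modulo $Q$ gives
$\sum_{\theta\in\frac1Q\Z/\Z}|A_v(\theta)|^2\le8$ whenever $L(v)\ge Q$. Summing
over the classes completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{few}}

Suppose that there are more than $\exp(n^\gamma)$ such shifts, with $n$ large.
Changing the sign of $\psi$ if necessary, we keep a set $\mathcal S$ of at
least half of them on which the sums are positive. Let $g$ be $h$ minus the
mean of $h_V$, so that $g_V=h_V^\circ$. Put $\beta:=\gamma/4$ and
$\Omega:=\lceil\exp(n^\beta)\rceil$.

\subsubsection*{Step 1. Two nearly equal averages of shifts}

We use a variant of the Horton--Strahler number. Nonempty sets of integers have
order at least $0$. A set has order at least $k+1$ if it contains two subsets
of order at least $k$ whose distance is at least
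$\Omega\max(1,\text{their diameters})$. Let $s(k,\Delta)$ be the largest size
of a set of order less than $k$ in an interval of length $\Delta$.

For $\Delta\ge4\Omega$, split the interval into $4\Omega$ equal parts. The
parts in which the set has order at least $k-1$ are at mutual distances less
than $\Delta/4$. Hence
$$s(k,\Delta)\le s(k,\Delta/2)+4\Omega\,s(k-1,\Delta).$$
It follows that $s(k,CL(V))\le(C\Omega n)^k$. So $\mathcal S$ has order at
least $n^{\gamma/2}+3$, and contains a corresponding binary tree of subsets.

Attach to each node the average, over the leaves $u$ below it, of the shifts
$g_V(\cdot+u)$. These averages form a martingale in $\ell^2(\Z)$, with squared
norms at most $4L(V)$. Each has scalar product at least $\eps L(V)$ with
$\psi$, so its squared norm is at least $cL(V)$. Martingale increments are
orthogonal. So at some node other than the root, the averages of the two
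children differ by at most $n^{-\beta}L(V)$ in squared norm.

We thus have integers $d\ge1$ and $D$, with $\Omega d\le D\le CL(V)/\Omega$,
and two convex combinations $P,P'$ of the functions $e(j\theta)$,
$0\le j\le d$, such that
\begin{equation}\label{PP}
\int|P(\theta)-e(D\theta)P'(\theta)|^2|\hat g_V|^2\le n^{-\beta}L(V),\qquad
\int|P|^2|\hat g_V|^2\ge cL(V).
\end{equation}
Here $\hat g_v(\theta):=\sum_ig_v(i)e(-i\theta)$. From now on,
$$t:=\log D\in[n^\beta,n],\qquad\alpha:=\beta/30,\qquad w:=t^\alpha.$$

\subsubsection*{Step 2. A sequence with an approximate period}

Let $N:=d\lceil\sqrt\Omega\rceil$. For every block $v$, define a sequence $F_v$
with values in the Hilbert space $L^2(\R/\Z)$ by
$$F_v(i):\ \xi\longmapsto P(\xi)\,N^{-1/2}\sum_{0\le j<N}g_v(i+j)e(-j\xi),
\qquad0\le i<L(v).$$
We denote the Hilbert norm by $|\cdot|$; thus $|F_v(i)|\le2$. If $u$ occurs in
$v$, then $F_u$ and $F_v$ agree on this occurrence except at its last $N$
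positions. Since $N/D$ is smaller than any power of $1/t$, these exceptions are
absorbed in all the bounds below.

For a unitary operator $\cU$, define the \emph{defect}
$$\df_{E,\cU}(F):=\sum_i|F(i)-\cU F(i+E)|^2,$$
where $i$ and $i+E$ range over the domain of $F$. We omit $\cU$ when it is the
identity.

Let $\cU$ be multiplication by the phase of $P'/P$ (taken to be $1$ where it is
undefined). We use the inequality $|1-re^{i\phi}|\ge\frac12|1-e^{i\phi}|$,
valid for $r\ge0$. With the Fej\'er kernel $\Phi_N$, Parseval's identity gives
$$\df_{D,\cU}(F_V)\le4\iint|P(\xi)-e(D\theta)P'(\xi)|^2\,
\Phi_N(\theta-\xi)\,|\hat g_V(\theta)|^2\,d\xi\,d\theta .$$
The polynomials $P$ and $P'$ are $2\pi d$-Lipschitz, and $d/N$ is negligible.
So \eqref{PP} yields
$$\df_{D,\cU}(F_V)\le Ct^{-\beta}L(V),\qquad\sum_i|F_V(i)|^2\ge cL(V).$$

Cut $V$ at $De^{w^2}$. All but $o(1)$ of $V$ is covered by blocks whose slope
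is within $o(1)$ of that of $V$. By averaging, one such block $U_1$ satisfies
the last two inequalities in place of $V$, with other constants. It is central,
of level $\asymp t$.

Next cut $U_1$ at $J_0D$, where $J_0$ is a large constant fixed in Step 5. One
of the resulting blocks, $Z_0$, lies within $Cw$ of the axis of $U_1$ and
satisfies
\begin{equation}\label{energy}
\sum_i|F_{Z_0}(i)|^2\ge cL(Z_0).
\end{equation}
Let $\cB(r)$ be the set of vertices within distance $r$ of $Z_0$. Each
$v\in\cB(w)$ has depth $\asymp w^2$ below $U_1$, so its occurrences fill a
proportion at least $c/w$ of $U_1$. Hence
\begin{equation}\label{start}
\df_{D,\cU}(F_v)\le Cwt^{-\beta}L(v)\qquad(v\in\cB(w)).
\end{equation}

\subsubsection*{Step 3. One period gives many}

\begin{lemma}\label{periods}
Let $J\le t$ be larger than some constant, let $r\asymp w$ with $r\le w$, and
let $N\le\eta E$. Suppose that $\df_{E,\cU}(F_v)\le\eta E$ for all
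$v\in\cB(r)$ with $L(v)\le JE$. Then there is a sequence $F^*$ of length
$M\asymp JE$ such that, for every $v\in\cB(cr)$ with $E\le L(v)\le M$,
$$\sum_{i<L(v)}|F_v(i)-F^*(i)|^2+\df_{L(v)}(F^*)\ \le\ CJ^2w^2\eta E .$$
\end{lemma}

\begin{proof}
Let $Z\in\cB(r)$ with $L(Z)\le JE$. Let $u$ be such that $L(u)\ge E$ and
$u+(1,1)$ is $Z$ or a descendant of $Z$. Then $Z$ contains two adjacent copies
of $u$. The sequence $H(i):=F_Z(i+L(u))-F_Z(i)$ vanishes on the first copy,
apart from $N$ positions. It also satisfies $\df_{E,\cU}(H)\le4\eta E$. Every
position is reached from that copy in at most $J$ steps of size $E$. Therefore
\begin{equation}\label{kink}
\df_{L(u)}(F_Z)\le CJ^2\eta E .
\end{equation}

Take $M:=\lfloor c_2JE\rfloor$. Consider the band of vertices with
$M\le L\le C_2M$, where $C_2$ is large and $c_2C_2$ is small. Let $Z=(a,b)$ be
in the band. Its first child $(a-1,b)$ is a prefix of $Z$. Apply \eqref{kink}
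with $u=(a-1,b)$ to the block $(a,b+1)$, which ends with $Z$. This shows that
the second child is also a prefix of $Z$, up to a squared error $CJ^2\eta E$.

Any two vertices of the band in $\cB(2cr)$ are joined, within the band and
$\cB(r/2)$, by $O(w)$ parent--child steps. So their first $M$ terms agree up to
a squared error $CJ^2w^2\eta E$. Let $F^*$ be one of these initial segments.

Finally, let $v$ be as in the statement. By increasing its first coordinate, we
see that $v$ is a prefix of a block of the band. Likewise $v+(1,1)$ is a block
of the band or a prefix of one, and \eqref{kink} applies with $u=v$.
\end{proof}

By \eqref{start}, the lemma applies with $E=D$ and $J$ a constant so large that
$M\ge L(Z_0)$. We obtain $F^*$ such that
\begin{equation}\label{first}
\sum_{i<L(v)}|F_v(i)-F^*(i)|^2+\df_{L(v)}(F^*)\le Cw^3t^{-\beta}D
\end{equation}
for all $v\in\cB(cw)$ with $D\le L(v)\le M$.

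\subsubsection*{Step 4. Periods at all smaller scales}

Put $K_1:=4/\alpha+2$, and let $K_2>K_1$ be a constant. We claim that every
$y\in[Dt^{-K_2},Dt^{-K_1}]$ is within a constant factor of an integer $E>0$
which is a sum of boundedly many terms $\pm L(v)$, with $v\in\cB(cw)$ and
$D\le L(v)\le CD$.

Choose $W_0$ at bounded distance from $Z_0$ with $2D\le L(W_0)\le CD$. Extend
$L$ analytically using the Gamma function. Both partial derivatives of $\log L$
at $W_0$ are $\asymp1$. By Dirichlet's theorem there is an integer vector $q$,
with coordinates of opposite signs, such that $|q|\le C\sqrt w$ and
$|q\cdot\nabla\log L(W_0)|\le C/\sqrt w$. Then
$$\varphi(x):=\frac{L(W_0+xq)}{L(W_0)}
=\exp\bigl(\lambda_1x+\lambda_2x^2+O(|q|^3|x|^3/t^2)\bigr),
\qquad|\lambda_2|\asymp|q|^2/t.$$
So $\lambda:=\max(|\lambda_1|,|\lambda_2|^{1/2})$ lies between $ct^{-1/2}$ and
$Cw^{-1/2}$.

As $t\to\infty$, the functions $\varphi(x/\lambda)$ have, locally uniformly in
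$\mathbb C$, only limit points of the form $\phi(x)=\exp(b_1x+b_2x^2)$ with
$\max(|b_1|,|b_2|)=1$. The recurrence
$\phi^{(j+1)}(0)=b_1\phi^{(j)}(0)+2jb_2\phi^{(j-1)}(0)$ shows that two
consecutive derivatives cannot both vanish at $0$. Hence, in any bounded range,
at least one of any two consecutive integers $j$ satisfies
$|\varphi^{(j)}(x)|\asymp\lambda^j$ for $|x|\le jw^{1/4}$.

For such a $j$, take the $j$-fold difference of $x\mapsto L(W_0+xq)$ with
integer steps $x_1,\dots,x_j\in[1,w^{1/4}]$. Its modulus is
$\asymp x_1\cdots x_j\lambda^jD$. Up to constant factors, these numbers cover
the interval $[\lambda^jD,\ w^{j/4}\lambda^jD]$. For $j\ge8/\alpha$ we have
$w^{j/4}\ge t^2$, so successive intervals overlap. They reach below
$Dt^{-K_2}$ for bounded $j$. This proves the claim.

If $J_0$ is large in terms of $K_2$, then from any position of $F^*$ the steps
$\pm L(v)$ can be performed, in a suitable order, without leaving $[0,M[$. So
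\eqref{first} gives $\df_E(F^*)\le Cw^3t^{-\beta}D$. The same bound follows for
the blocks in \eqref{first}.

Put $J:=t^{\beta/5}$. Every $v\in\cB(cw)$ with $E\le L(v)\le JE$ fills a
proportion at least $c/\log t$ of one of those blocks, of length $\asymp D$.
(We decrease $c$ as needed.) So Lemma~\ref{periods} applies again, with $\cU$
the identity and $\eta=CJw^3t^{-\beta}\log t$. It gives a sequence $F^*_E$ of
length $M_E\asymp JE$ such that
\begin{equation}\label{second}
\sum_{i<L(v)}|F_v(i)-F_E^*(i)|^2+\df_{L(v)}(F_E^*)\le E/J
\end{equation}
for all $v\in\cB(cw)$ with $E\le L(v)\le M_E$.

Let $\sigma$ be the spectral measure of $F_{Z_0}$, that is
$$d\sigma:=L(Z_0)^{-1}\Bigl|\sum_iF_{Z_0}(i)e(-i\theta)\Bigr|^2d\theta .$$
Its mass is at most $4$. Cut $Z_0$ at $M_E$, and apply \eqref{second} to the
pieces. If $E\le L(v)\le\sqrt J\,E$, only a proportion $O(J^{-1/2})$ of the
pairs $(i,i+L(v))$ straddle two pieces. Letting $E$ vary, we obtain
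\begin{equation}\label{aligned}
\int|e(\theta L(v))-1|^2d\sigma(\theta)\le CJ^{-1/2}
\end{equation}
for all $v\in\cB(cw)$ with $Dt^{1-K_2}\le L(v)\le Dt^{-K_1}$.

\subsubsection*{Step 5. Conclusion}

Take a vertex $W$ at distance $O(\log t)$ from $Z_0$ with
$L(W)\asymp Dt^{-K}$. Let $I$ be a segment of length $cw$, centred at $W$ and
tangent to the level curve of $L$. Along $I$, the function $L$ varies by a
bounded factor. Choose $\rho:=C\log t\ge C_0\log t$ so large that all vertices
within $cw/4$ of $W$ with $L(W)t^{-2}\le L\le L(W)$ are within $\rho$ of $I$.
Then choose $K$ and $K_2$ so that \eqref{aligned} applies to all vertices
within $2\rho$ of $I$. This fixes $J_0$.

There are at most $w^2=o(J^{1/2})$ such vertices. So the hypothesis of
Lemma~\ref{exact} holds for all $\theta$ outside a set of $\sigma$-measure
$o(1)$. Let $Q$ be the gcd of the lengths of the vertices within $\rho$ of $I$.
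Then $\sigma$ is concentrated, up to $o(1)$, within $1/L(W)$ of $\frac1Q\Z$.

Choose $E$ with $M_E\asymp L(W)/t$. We get $\df_{jQ}(F_{Z_0})=o(L(Z_0))$,
uniformly for $1\le j\le M_E/Q$. Cut $Z_0$ at $M_E$. All the pieces have
lengths divisible by $Q$. Averaging over $j$, we find a piece $v$ such that
$F_v$ is within $o(1)$, in mean square, of a $Q$-periodic sequence $F^\sharp$.

By \eqref{second}, every block of $\cB(cw)$ with length $\asymp L(v)$ and at
most $L(v)$ is then within $o(1)$ of a prefix of $F^\sharp$. Cut $Z_0$ at
$L(v)$. By \eqref{energy}, the mean of $|F^\sharp|^2$ over a period is at least
$c$.

Finally, let $U_2$ be a vertex near the ray through $W$, of level
$|W|+\lfloor\sqrt w\rfloor$. Cut it at $L(v)$. The pieces lie within
$C\sqrt w$ of $W$, so their lengths are divisible by $Q$. Thus $F_{U_2}$ is
within $o(1)$ of $F^\sharp$ in mean square. Its projection on the $Q$-periodic
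sequences therefore has mean square at least $c$.

Up to the $N$ boundary terms, the Fourier transform of $F_{U_2}$ has norm
$$|\hat g_{U_2}(\theta)|\,\bigl(|P|^2*\Phi_N(\theta)\bigr)^{1/2}
\le|\hat g_{U_2}(\theta)|.$$
The boundary terms contribute $O((N^2+NQ)/L(U_2)^2)=o(1)$ to the mean square of
the projection. Consequently
$$\sum_{\theta\in\frac1Q\Z/\Z}|A_{U_2}(\theta)|^2\ge c.$$
The term $\theta=0$ is $o(1)$, because the slopes of $U_2$ and $V$ differ by
$o(1)$. Each descendant of $U_2$ of depth at most $c\sqrt w$ is a concatenation
of pieces. So all the other $\theta$ satisfy $G_{U_2}(\theta)\ge c\sqrt w$.
This contradicts Proposition~\ref{major}.\qed

\subsection{Proof of Theorem \ref{far}}

Lay the two blocks on $\Z$ with the given shift, and let $\tau$ be a uniform
position in $V$. Put $H:=n^{0.59}$ in case (i), and $H:=n^\gamma$ in case (ii).
Cut both blocks at $\Lambda:=L(V)e^{-CH}$, with $C$ large. All the pieces are
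central, have length $\asymp\Lambda$, and lie within $O(H)$ of $V$ or $U$. If
$\tau$ is also in $U$, let $\xi$ and $\zeta$ be the starting points of the two
pieces containing $\tau$. We shall show that the shift $\xi-\zeta$ is widely
spread.

\emph{Gates.} A \emph{gate} is a modulus $q$ together with a \emph{zone} of
vertices on which $q$ divides $L$. Only vertices within $O(H)$ of $V$ or $U$
matter. We write $(x,y)$ for such a vertex.

In case (i), let $M:=\max(a,b)$. Every interval $[s-s^{0.525},s]$ with $s$
large contains a prime \cite{BHP}. So there are at least $n^{0.06}$ primes
$\ell\in[M-H,M-n^{0.3}]$. Take $q:=\ell$ and the zone $\max(x,y)<\ell$. Since
$x+y\ge\ell$, the prime $\ell$ divides $L$ on the zone. It does not divide
$L(\ell,y)$ or $L(y,\ell)$ for $y<\ell$.

In case (ii), keep at least $\eps n^\gamma/3$ of the given integers $A$, at
mutual distances at least $2$ and smaller than $a-\log n$. Let $\ell$ be the
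prime attached to $A$. In the relevant region, $A$ is the only multiple of
$\ell$ among the values of $x$, and there is none among the values of $y$ or of
$x+y$. So the $\ell$-adic valuation of $L$ equals a constant $m$ for $x\ge A$,
and is larger for $x<A$. Take $q:=\ell^{m+1}$ and the zone $x<A$.

With probability $1-o(1)$, both descents enter all the zones before reaching
the cut.

\emph{One gate.} Let $Z$ be the first block on the descent from $V$ with
$\max(x,y)=\ell+1$ in case (i), or with $x=A+1$ in case (ii). Let $Y$ be the
first block on the descent from $U$ which is in the zone. Call the gate
\emph{open} if $Z$ is contained in $Y$, as an interval of $\Z$, and if
moreover, in case (i), the smaller coordinate of $Z$ is less than $\ell$. Once
the shift is fixed, this depends only on the interval $Z$.

Each gate is open for all but $o(1)$ of the positions common to $V$ and $U$,
the proportion being taken in $V$. In case (ii) this holds because $Y=U$ and
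$L(Z)=o(L(U))$. In case (i), both descents stay within $n^{0.296}$ of their
axes with probability $1-o(1)$. By Stirling's formula, $\log L$ is homogeneous
of degree one up to $O(\log n)$. With $M':=\max(a',b')$, we get
$$\log L(Z)=\frac\ell M\log L(V)+O(n^{0.296}),\qquad
\log L(Y)=\min\Bigl(1,\frac\ell{M'}\Bigr)\log L(U)+O(n^{0.296}).$$
So $L(Z)\le e^{-cn^{0.3}}L(Y)$, and $Z$ rarely meets an end of $Y$. Also, $Z$
has depth at least $n^{0.3}-1$, so its smaller coordinate is $\ell$ or $\ell+1$
with probability $o(1)$.

Suppose that the gate is open. Then $\zeta$ is congruent modulo $q$ to the
starting point of $Y$. Suppose first that $Z=(A+1,y)$, where $A=\ell$ in case
(i). The descent next visits a block $(A,y')$. All the blocks that it skips
after that are in the zone. So $\xi$ is congruent to the starting point of
$(A,y')$. The block $Z$ begins with $(A,y)$ followed by $(A,y-1)$. Each of them
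has conditional probability at least $c$, and their starting points differ by
$L(A,y)\not\equiv0\pmod q$.

If $Z=(x,\ell+1)$, the same argument applies to the end points of its last two
blocks $(x-1,\ell)$ and $(x,\ell)$. In both cases, the residue of $\xi-\zeta$
modulo $q$ is decided before the block $Z$ of the next gate is reached.
Conditionally on the past, it takes no value with probability more than $1-c$.

\emph{All gates.} By Markov's inequality, at least half of the gates are open
for all but $o(1)$ of the common positions. Outside a set of positions of
probability $o(1)$, it follows that each integer is the value of $\xi-\zeta$
with probability at most $\exp(-n^{\gamma_1})$. Here $\gamma_1:=1/20$ in case
(i), and $\gamma_1:=\gamma/2$ in case (ii).

Fix a small $\eps_1>0$. Call a triple $(V',U',s)$, made of two possible pieces
and a shift, \emph{bad} if
$$\Bigl|\sum_ih^\circ_{V'}(i)h^\circ_{U'}(i+s)\Bigr|>\eps_1\Lambda.$$
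By Theorem~\ref{few}, there are at most $Cn^4\exp(n^{\gamma_1/2})$ bad triples.
So they occupy only $o(L(V))$ positions.

The means of $h$ on $V$, on $U$ and on their pieces differ by $o(1)$, and there
are $O(L(V)/\Lambda)$ overlapping pairs of pieces. Splitting the correlation
according to these pairs bounds it by $(C\eps_1+o(1))L(V)$.\qed

\subsection{Proof of Theorem \ref{main}}

We may assume $\gamma\le0.3$. Some ergodic joining $\lambda$ is not the product
measure. So there are a dyadic function $h$ with $|h|\le1$ and a set
$B\subset Y$ such that
$$c_0:=\int\Bigl(h(x)-\int h\,d\mu_p\Bigr)\mathbf 1_B(y)\,d\lambda\ne0 .$$
Let $N$ be large and $\Lambda:=N/4$. Let $V(x)$ be the longest tower of height
at most $\Lambda$ that contains $x$. Let $(a_0,b_0)$ be the real point of slope
$p$ at which $L=\Lambda$, and put $n:=a_0+b_0\asymp\log N$.

Call a vertex \emph{typical} if it is a possible value of $V(x)$ and lies
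within $n^{0.6}$ of $(a_0,b_0)$. Then $V(x)$ is typical with probability
$1-o(1)$. Typical vertices are central, have $L\asymp N$, and have probability
$O(n^{-1/2})$ each. Only $O(1)$ of them share a given value of $\max(a,b)$.

Apply the pointwise ergodic theorem in both time directions. With
$\lambda$-probability $1-o(1)$, the average of the above integrand along the
orbit is $c_0+o(1)$ on every subinterval of $[-N,N]$ of length at least $cN$.
This includes the passage through the tower $V(x)$.

Fix $\eps$ small. Outside a set of $\lambda$-measure $o(1)$, we obtain the
following. If the $N$-name of $S^{-u}y$ is $\eps$-close to a word $\psi$, with
$u\in[N/4,3N/4]$, then
\begin{equation}\label{corr}
\Bigl|\sum_ih^\circ_{V(x)}(i)\,\psi(i+u-j(x))\Bigr|\ge\tfrac12|c_0|\,L(V(x)),
\end{equation}
where $j(x)$ is the height of $x$ in its tower.

\emph{The bound on $K_B$.} Take $u=\lfloor N/2\rfloor$. Given $V(x)$, the
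height $j(x)$ is uniform. By Theorem~\ref{few}, \eqref{corr} has probability at
most $C\exp(n^{\gamma/2})/N$ for each word $\psi$, on the event that $V(x)$ is
typical. Hence $K_B(\eps,N)\ge cN\exp(-n^{\gamma/2})$.

\emph{Local rank.} Let $\cV(\psi)$ be the set of typical $V$ such that
$h_V^\circ$ satisfies the inequality \eqref{corr} for some shift of $\psi$.
Consider vertices of $\cV(\psi)$ such that Theorem~\ref{far}, with a
sufficiently small constant, applies to each pair. The corresponding shifts of
the $h_V^\circ$ are almost orthogonal, and each has scalar product at least
$cN$ in modulus with $\psi$. By Bessel's inequality, there are at most $C$ such
vertices.

By case (i), the values of $\max(a,b)$ on $\cV(\psi)$ are therefore covered by
$C$ intervals of length $Cn^{0.3}$. Thus
\begin{equation}\label{onefifth}
\mu_p\{x:V(x)\in\cV(\psi)\}\le Cn^{-1/5}.
\end{equation}
The bound on $K_B$ shows that $Y$ is aperiodic. Suppose it has local rank one.
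Then, for arbitrarily large $N$, there is a tower of height $N$ and measure at
least $\kappa$ in which at least half of the columns have names $\eps$-close to
a single word $\psi$. The points in the middle half of these columns have
measure at least $\kappa/5$. This contradicts \eqref{corr} and
\eqref{onefifth}.

\emph{The bound on $R_B$.} Put $\gamma':=\gamma/2$. For
$|a-a_0|\le2\sqrt n$, let $b(a)$ be the largest $b$ with $L(a,b)\le\Lambda$.
Taylor's formula gives
$$b(a)=b_0-\vartheta(a-a_0)+O(1),\qquad\vartheta:=\frac{\log p}{\log(1-p)}.$$
The probability that $V(x)=(a,b(a))$ is at least $cn^{-1/2}$.

Call an integer $A\in[a_0+\frac12\sqrt n,\ a_0+\sqrt n]$ \emph{useful} if it
has a prime factor $\ell\in[2n^{0.4},n^{0.45}]$ with
$\operatorname{dist}(b(A),\ell\Z)\ge3n^{1/3}$. If $\vartheta\notin\Z$, at least
one of any two consecutive multiples of $\ell$ is useful. If $\vartheta\in\Z$,
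all multiples of $\ell$ are useful, unless $\ell$ divides an integer within
$O(n^{1/3})$ of $b_0+\vartheta a_0$. This excludes only $O(n^{1/3})$ primes.

By Mertens' theorem, the sum of $1/\ell$ over the remaining primes tends to
$\log(9/8)$. Each $A$ has at most two prime factors in this range. So there are
at least $c\sqrt n$ useful integers.

Let $\cW$ be the set of vertices $(a,b(a))$ such that at least
$c'n^{\gamma'}$ integers of $]a-\frac12n^{\gamma'},a]$ are useful. For $c'$
small, counting in two ways gives $|\cW|\ge c\sqrt n$. Hence
$\mu_p\{V(x)\in\cW\}\ge c$, with $c$ independent of $\gamma$.

Take two vertices of $\cW$ whose first coordinates differ by at least
$2n^{\gamma'}$. If the difference is at most $n^{0.305}$, they satisfy (ii).
Otherwise they satisfy (i); here we use that $a>b$ on $\cW$ when $p=1/2$.
Bessel's inequality now gives
$$\mu_p\{x:V(x)\in\cV(\psi)\cap\cW\}\le Cn^{\gamma'-1/2}.$$
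For $\eps$ small, \eqref{corr} then shows that
$R_B(\eps,N)\ge cn^{1/2-\gamma'}$.\qed

\subsection{Proof of Theorem \ref{sharp}}

For the lower bounds, apply the preceding proof to the diagonal joining, with a
dyadic function $h$ correlated with $\mathbf 1_B$.

For the upper bounds, approximate $B$ by a dyadic set. By Markov's inequality,
it is enough to treat that set. Cut the orbits at $CN$, with $C$ large in terms
of $\eps$. Outside a set of arbitrarily small measure, the time interval
$[-N,N]$ lies inside a single piece, and this piece is one of
$O(\sqrt{\log N})$ blocks. These blocks contain $O(N\sqrt{\log N})$ subwords of
length $N$. Only $O(\sqrt{\log N})$ of the subwords start at a multiple of
$\lfloor N/4\rfloor$, and they suffice for $R_B$.\qed

\section{Open problems and conjectures}

\subsection{Self-joinings}

The method does not classify the self-joinings of $T$, and it does not prove
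strong mixing. The obstacle is in the proof of Theorem~\ref{far}. When two
copies of the same block are superposed with a tiny shift, crossing a gate
creates no new shifts, and we cannot control how long this situation lasts.

\subsubsection*{Question}
Can the distance $n^{0.3}$ in Theorem~\ref{far} be replaced by a constant? Is
the number of shifts in Theorem~\ref{few} bounded independently of $n$?

\subsection{Other transformations}

The proof of Lemma~\ref{periods} uses the standard order of the Pascal graph,
and Lemma~\ref{exact} uses the first-order recurrence $\cR L=0$. It would be
interesting to obtain Theorem~\ref{main} for other orders, and for the
generalized Pascal-adic transformations discussed in \cite{JRV}.

\appendix
\section{Construction of the Pascal-adic transformation}

Write $x\in[0,1[$ in base $2$. The tower $(a,b)$ consists of the dyadic
intervals of length $2^{-a-b}$ whose digit strings have $a$ ones and $b$ zeros.
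Its rungs are ordered inductively. First come those with last digit $1$,
ordered as in $(a-1,b)$. Then come those with last digit $0$, ordered as in
$(a,b-1)$. The map $T$ translates each rung onto the next one. This defines $T$
outside a countable set and gives \eqref{concat}. Under $\mu_p$, the digits are
independent and equal to $1$ with probability $p$.

The descent from $v$ is sampling without replacement. Stirling's formula and
Hoeffding's inequality give the following, for $v$ central.
\begin{itemize}
\item At depth $j\le2|v|/3$, each vertex has probability at most $C/\sqrt j$.
For fixed $K$ and large $j$, each vertex within $K\sqrt j$ of the axis has
probability at least $c_K/\sqrt j$.
\item At depth $j$, or at level $j$, the distance to the axis exceeds $x$ with
probability at most $2\exp(-cx^2/j)$.
\item Each step between central vertices divides $L$ by a factor in $[1+c,C]$.
\item For $h$ dyadic, the mean of $h_v$ is $\int h\,d\mu_{a/|v|}+O(1/|v|)$.
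\end{itemize}

\begin{thebibliography}{99}

\bibitem{AP} T.~Adams and K.~Petersen, \emph{Binomial-coefficient multiples of
irrationals}, Monatsh. Math. \textbf{125} (1998), 269--278.

\bibitem{BHP} R.~C.~Baker, G.~Harman and J.~Pintz, \emph{The difference between
consecutive primes, II}, Proc. London Math. Soc. \textbf{83} (2001), 532--562.

\bibitem{Bo} T.~Bousch, \emph{Une \'equation cohomologique li\'ee \`a la
transformation de Pascal}, preprint, 2026.

\bibitem{F97a} S.~Ferenczi, \emph{Systems of finite rank}, Colloq. Math.
\textbf{73} (1997), 35--65.

\bibitem{F97b} S.~Ferenczi, \emph{Measure-theoretic complexity of ergodic
systems}, Israel J. Math. \textbf{100} (1997), 189--207.

\bibitem{Fu} H.~Furstenberg, \emph{Disjointness in ergodic theory, minimal
sets, and a problem in Diophantine approximation}, Math. Systems Theory
\textbf{1} (1967), 1--49.

\bibitem{GT} B.~Green and T.~Tao, \emph{The quantitative behaviour of
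polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012),
465--540.

\bibitem{JR} \'E.~Janvresse and T.~de la Rue, \emph{The Pascal adic
transformation is loosely Bernoulli}, Ann. Inst. H. Poincar\'e Probab. Statist.
\textbf{40} (2004), 133--139.

\bibitem{JRV} \'E.~Janvresse, T.~de la Rue and Y.~Velenik, \emph{Self-similar
corrections to the ergodic theorem for the Pascal-adic transformation}, Stoch.
Dyn. \textbf{5} (2005), 1--25.

\bibitem{KT} A.~Katok and J.-P.~Thouvenot, \emph{Slow entropy type invariants
and smooth realization of commuting measure-preserving transformations}, Ann.
Inst. H. Poincar\'e Probab. Statist. \textbf{33} (1997), 323--338.

\bibitem{Kr} C.~Krattenthaler, \emph{Advanced determinant calculus}, S\'em.
Lothar. Combin. \textbf{42} (1999), B42q.

\bibitem{LSV} D.~Lind, K.~Schmidt and E.~Verbitskiy, \emph{Homoclinic points,
atoral polynomials, and periodic points of algebraic $\Z^d$-actions}, Ergodic
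Theory Dynam. Systems \textbf{33} (2013), 1060--1081.

\bibitem{LMM} A.~A.~Lodkin, I.~E.~Manaev and A.~R.~Minabutdinov,
\emph{Asymptotic behavior of the scaling entropy of the Pascal adic
transformation}, J. Math. Sci. \textbf{174} (2011), 28--35.

\bibitem{LM} A.~A.~Lodkin and A.~R.~Minabutdinov, \emph{Limiting curves for the
Pascal adic transformation}, J. Math. Sci. \textbf{216} (2016), 94--119.

\bibitem{MP} X.~M\'ela and K.~Petersen, \emph{Dynamical properties of the
Pascal adic transformation}, Ergodic Theory Dynam. Systems \textbf{25} (2005),
227--256.

\bibitem{V11} A.~M.~Vershik, \emph{The Pascal automorphism has a continuous
part in the spectrum. I}, arXiv:1103.4898.

\end{thebibliography}

\end{document}
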